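\documentclass[12pt, reqno]{amsart}
\usepackage[a4paper, centering, total={170mm,240mm}]{geometry}
\usepackage{amssymb,amsmath,amsthm,amsfonts}

\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\ii{\mathrm{i}}
\def\HH{\mathcal{H}}
\def\VN{\operatorname{VN}}

\newtheorem{prop}{\bf Proposition}[section]
\newtheorem{thm}[prop]{\bf Theorem}
\newtheorem{cor}[prop]{\bf Corollary}
\newtheorem{lem}[prop]{\bf Lemma}

\begin{document}

\title[$M_d$-Norms and Amenability]{{\bf\Large The $M_d$-Norms and Amenability}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a discrete group $G$ is amenable as soon as the norms of Pisier's multiplier algebras $M_d(G)$ and $M_{d+1}(G)$ agree on finitely supported functions for a single value of $d$. Every unitarisable group satisfies this condition, so this strengthens both Vergara's theorem on groups with $M_d$-AP and the recent solution of the Dixmier problem. We also obtain a linear lower bound for the growth of these norms, valid for all non-amenable groups. Finally, we show that the spaces $M_d(G)$ themselves are pairwise distinct if $G$ is non-amenable and its amenable radical is not virtually abelian.
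\end{abstract}

\begingroup
\def\uppercasenonmath#1{}
\let\MakeUppercase\relax
\maketitle
\endgroup

\section{{\bf Introduction}}

A discrete group $G$ is \textit{unitarisable} if each representation $\pi:G\to\mathcal{B}(H)$ on a Hilbert space with $\sup_t\|\pi(t)\|<\infty$ is similar to a unitary representation. Amenable groups have this property \cite{Day,Dix}, and Dixmier asked whether they are the only ones.

In order to study this problem, Pisier \cite{Pis} considered the following spaces. For $d\geq 1$, a function $\varphi:G\to\C$ belongs to $M_d(G)$ if it admits a factorisation
\begin{align*}
\varphi(t_1\cdots t_d)=\xi_1(t_1)\cdots\xi_d(t_d),\quad\forall t_1,\ldots,t_d\in G,
\end{align*}
with bounded maps $\xi_i:G\to\mathcal{B}(H_i,H_{i-1})$, Hilbert spaces $H_i$, and $H_0=H_d=\C$. Its norm is the infimum of $\prod_i\sup_t\|\xi_i(t)\|$. Writing $B(G)$ for the Fourier--Stieltjes algebra, we have
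\begin{align}\label{norms}
\|\varphi\|_\infty=\|\varphi\|_{M_1(G)}\leq\|\varphi\|_{M_2(G)}\leq\|\varphi\|_{M_3(G)}\leq\cdots\leq\|\varphi\|_{B(G)}.
\end{align}
The equality $M_2(G)=B(G)$ characterises amenability \cite{Boz}. The connection with Dixmier's question comes from \cite[Theorem 2.9]{Pis}.

\begin{thm}[Pisier]\label{Thm_Pis}
If $G$ is unitarisable, then $M_d(G)=B(G)$ for some $d$.
\end{thm}

Vergara \cite[Theorem 1.2]{Ver} deduced from this that a unitarisable group is amenable provided that it has the $M_d$-approximation property ($M_d$-AP) for all $d$. In 2026, OpenAI \cite{OAI1} removed the approximation hypothesis and thus solved the Dixmier problem for discrete groups; see also \cite{Ale}. The companion paper \cite{OAI2} solves Kadison's similarity problem.

Taken together, these two results show that $M_d(G)\neq B(G)$ for all $d$ when $G$ is not amenable. Indeed, equality would make every uniformly bounded representation extend boundedly to $C^*(G)$. Since the last norm in \eqref{norms} is the supremum of the others \cite{BlePau}, the sequence of norms must then change infinitely often. This argument does not say where it changes, or how fast it grows. Our main result shows that it changes at every step.

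\begin{thm}\label{Thm_1}
Let $G$ be a discrete group and let $d\geq 2$. Then $G$ is amenable if and only if
\begin{align}\label{hyp}
\|\varphi\|_{M_d(G)}=\|\varphi\|_{M_{d+1}(G)},\quad\forall\varphi\in\C[G].
\end{align}
\end{thm}

Using Theorem \ref{Thm_Pis} and an elementary argument, we will see that every unitarisable group satisfies \eqref{hyp} for all large $d$ (Proposition \ref{Prop_unit}). Hence Theorem \ref{Thm_1} contains \cite[Theorem 1.2]{Ver}, as well as the amenability of all unitarisable groups. Its hypothesis involves a single pair of consecutive norms, and only scalar functions of finite support.

Theorem \ref{Thm_1} is the first case of a quantitative statement. For $D\geq d$, define
\begin{align*}
C_G(d,D)=\sup\left\{\|\varphi\|_{M_D(G)}\ :\ \varphi\in\C[G],\ \|\varphi\|_{M_d(G)}\leq 1\right\}\in[1,\infty].
\end{align*}

\begin{thm}\label{Thm_2}
Let $G$ be a non-amenable discrete group. For all $d\geq 1$ and $j\geq 0$,
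\begin{align*}
C_G\big(d,(2j+1)d+1\big)>\kappa_j,\qquad\text{where}\quad\kappa_j=\frac{1}{\sin\frac{\pi}{4j+2}}.
\end{align*}
In particular,
\begin{align*}
C_G(d,d+1)>1,\qquad C_G(d,3d+1)>2,\qquad\liminf_{D\to\infty}\frac{C_G(d,D)}{D}\geq\frac{2}{\pi d}.
\end{align*}
\end{thm}

Thus, for $d\geq 2$, the function $D\mapsto C_G(d,D)$ is either identically $1$, or it grows at least linearly, at a rate that does not depend on the group.

One may also ask whether the spaces $M_d(G)$ differ as sets. Pisier \cite[Theorem 5.1]{Pis} proved this for the free group $\F_\infty$, and Vergara \cite[Proposition 1.5]{Ver2} extended it to groups with a non-abelian free subgroup. Theorem \ref{Thm_1} implies it for the infinite direct power of any non-amenable group; see Corollary \ref{Cor_power}. We also prove it for the following class.

\begin{thm}\label{Thm_3}
Let $G$ be a non-amenable discrete group with an amenable normal subgroup that is not virtually abelian. Then $C_G(d,d+1)=\infty$ and $M_{d+1}(G)\neq M_d(G)$ for all $d\geq 2$.
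\end{thm}

Let us describe the proof of Theorem \ref{Thm_1}. The $M_d$-norm is dual to a convex subset $Y_d$ of the group von Neumann algebra. These sets satisfy $Y_dY_2\subset Y_{d+1}$, and $Y_2$ contains every unitary supported on a cyclic subgroup. If $Y_{d+1}=Y_d$, the Lie product formula therefore puts all unitaries in $Y_d$. We rule this out by constructing operators whose commutators with group elements are uniformly bounded, and whose commutators with certain unitary matrices over $\C[G]$ are large. The passage from matrices to scalars relies on the commutator estimate of \cite{OAI2}, stated below as Theorem \ref{Thm_Kad}. The proof of Theorem \ref{Thm_3} does not use that estimate.

Several ideas are borrowed. Although we do not use the theorem of \cite{OAI1}, we take from its proof the idea of combining a sparse splitting of the edges of a Cayley graph with random matrices. Products that alternate group elements with a unitary matrix underlie Pisier's examples in \cite[\S 5]{Pis}, and the use of matrix units inside the algebra is in the spirit of \cite{Pis2}. The constants $\kappa_j$ come from oblivious amplitude amplification \cite{BCCKS}, a technique from quantum computing. See \cite{ABP} for the relation between quantum algorithms and completely bounded forms.

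Our results fall short of the following statement, which we have been unable to prove or disprove.

\noindent{\bf Question:} Is it true that $M_{d+1}(G)\neq M_d(G)$ for all $d$ and all non-amenable groups $G$?

\subsection{Organisation of the paper}
Section \ref{Sec_chains} introduces the sets $Y_d$ and shows that unitarisable groups satisfy \eqref{hyp}. Section \ref{Sec_thin} contains the construction that uses non-amenability. Theorems \ref{Thm_1} and \ref{Thm_2} are proved in Section \ref{Sec_norms}, and Theorem \ref{Thm_3} in Section \ref{Sec_strict}.

\section{{\bf Chains and dual unit balls}}\label{Sec_chains}

All groups are discrete. We regard $\C[G]$ as a $*$-algebra under convolution, and we write $\langle\varphi,f\rangle=\sum_t\varphi(t)f(t)$. A \textit{letter} is a diagonal matrix $\operatorname{diag}(\delta_{s_1},\ldots,\delta_{s_p})$ with $s_1,\ldots,s_p\in G$. A \textit{chain of length} $d$ is a matrix over $\C[G]$ of the form
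\begin{align}\label{chain}
\alpha_0D_1\alpha_1D_2\cdots D_d\alpha_d,
\end{align}
where the $D_i$ are letters and the $\alpha_i$ are rectangular scalar matrices of norm at most $1$. Let $K_d=K_d(G)\subset\C[G]$ be the set of $1\times 1$ chains of length $d$. For every $\varphi\in M_d(G)$,
\begin{align}\label{duality}
\|\varphi\|_{M_d(G)}=\sup_{f\in K_d}|\langle\varphi,f\rangle|.
\end{align}
This is the description of the predual of $M_d(G)$ in \cite[\S 3]{Pis}. It combines two standard facts; see \cite[Chapters 14 and 17]{Pau}. First, $\|\varphi\|_{M_d(G)}$ is the norm of the form $(t_1,\ldots,t_d)\mapsto\varphi(t_1\cdots t_d)$ on the Haagerup tensor product of $d$ copies of $\max\ell_1(G)$. Second, chains of length one are dense in the matrix unit balls of $\max\ell_1(G)$.

Direct sums and adjoints of chains of length $d$ are again chains of length $d$. Multiplying a direct sum by a row and a column, we see that $K_d$ is absolutely convex. The next observation allows us to save one letter in a product.

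\begin{lem}\label{Lem_merge}
Let $D,D'$ be letters of sizes $p,q$, let $t\in G$, and let $x\in\C^p$, $y\in\C^q$ be columns of norm at most $1$. Then the $p\times q$ matrix $(Dx)\delta_t(y^TD')$ is a chain of length one. Consequently, $K_aK_b\subset K_{a+b-1}$ for all $a,b\geq 1$.
\end{lem}
\begin{proof}
Write $D=\operatorname{diag}(\delta_{s_i})$ and $D'=\operatorname{diag}(\delta_{s'_j})$. The matrix in question has entries $x_iy_j\delta_{s_its'_j}$, so it equals
\begin{align*}
(1_p\otimes y^T)\operatorname{diag}\big(\delta_{s_its'_j}\big)_{(i,j)}(x\otimes 1_q).
\end{align*}
For the second assertion, apply this with $t=e$ to the last letter of the first chain and the first letter of the second one.
\end{proof}

Let $\lambda$ be the left regular representation, and let $\VN(G)=\lambda(G)''$, with its canonical trace $\tau$. We identify $x\in\VN(G)$ with $x\delta_e\in\ell_2(G)$, so that $\|x\|_2^2=\tau(x^*x)$. On bounded sets, products and adjoints are continuous for $\|\cdot\|_2$. The predual of $\VN(G)$ is the Fourier algebra $A(G)$, which is the closure of $\C[G]$ in $B(G)$. The pairing is $\langle\varphi,\lambda(t)\rangle=\varphi(t)$.

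We define $Y_d$ as the weak* closure of $\lambda(K_d)$. This is an absolutely convex, self-adjoint subset of the unit ball of $\VN(G)$, and it contains $1$. By convexity, it is also the $\|\cdot\|_2$-closure of $\lambda(K_d)$. Hence Lemma \ref{Lem_merge} gives
\begin{align}\label{prod}
Y_aY_b\subset Y_{a+b-1}.
\end{align}
By \eqref{duality},
\begin{align}\label{dualityY}
\|\varphi\|_{M_d(G)}=\sup_{x\in Y_d}|\langle\varphi,x\rangle|,\quad\forall\varphi\in A(G).
\end{align}
The Hahn--Banach theorem and the density of $\C[G]$ in $A(G)$ now show that, for $1\leq C<\infty$,
\begin{align}\label{polar}
C_G(d,D)\leq C\quad\Longleftrightarrow\quad Y_D\subset C\,Y_d.
\end{align}

At the cost of two extra letters, the scalar matrices in \eqref{chain} may be replaced by matrices over an amenable subgroup.

\begin{lem}\label{Lem_amen}
Let $A$ be an amenable subgroup of $G$ and let $m\geq 0$. Let $D_1,\ldots,D_m$ be letters, and let $b_0,\ldots,b_m$ be matrices over $\VN(A)$ of norm at most $1$, with sizes such that
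\begin{align*}
x=b_0\lambda(D_1)b_1\cdots\lambda(D_m)b_m
\end{align*}
is a $1\times 1$ matrix. Then $x\in Y_{m+2}$. In particular, $Y_2$ contains the unit ball of $\VN(A)$.
\end{lem}
\begin{proof}
For a finite non-empty set $F\subset A$, consider the row $r=|F|^{-1/2}(\delta_s)_{s\in F}$. Given a contractive $p\times q$ matrix $b$ over $\VN(A)$, let $\beta$ be its compression to an operator $\ell_2(F)^q\to\ell_2(F)^p$. This is a scalar contraction with entries $b_{ij}(ss'^{-1})$, where $s,s'\in F$. Put
\begin{align*}
b^F=(1_p\otimes r)\,\beta\,(1_q\otimes r^*).
\end{align*}
Then $\|\lambda(b^F)\|\leq 1$ and
\begin{align*}
b^F_{ij}(t)=\frac{|F\cap tF|}{|F|}\,b_{ij}(t),\quad\forall t\in G.
\end{align*}
Along a F{\o}lner net of $A$, the entries of $\lambda(b^F)$ therefore converge to those of $b$ in $\|\cdot\|_2$. So it is enough to show that $b_0^FD_1b_1^F\cdots D_mb_m^F\in K_{m+2}$. In this product, the scalar contractions $\beta_0,\ldots,\beta_m$ separate the $m+2$ factors
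\begin{align*}
r,\quad(1\otimes r^*)D_1(1\otimes r),\quad\ldots,\quad(1\otimes r^*)D_m(1\otimes r),\quad r^*.
\end{align*}
The first and the last are chains of length one. The others are direct sums of matrices $r^*\delta_t\,r$, so they are chains of length one by Lemma \ref{Lem_merge}.
\end{proof}

The following lemma is oblivious amplitude amplification \cite{BCCKS}, written in the language of chains.

\begin{lem}\label{Lem_amp}
Let $d\geq 1$ and $j\geq 0$. Every unitary in $\kappa_jY_d$ belongs to $Y_{(2j+1)d}$.
\end{lem}
\begin{proof}
Let $p_j$ be the polynomial such that $\sin((2j+1)\theta)=\sin\theta\;p_j(\sin^2\theta)$. We claim that
\begin{align}\label{cheb}
f\,p_j(f^*f)\in K_{(2j+1)d},\quad\forall f\in K_d.
\end{align}
Write $f$ as in \eqref{chain}. After enlarging the letters and padding the $\alpha_i$ with zeros, we may assume that all the letters have the same size. A square contraction is the mean of two unitary matrices, and a complex vector of norm at most $1$ is the mean of two unit vectors. Expanding the product and taking the direct sum of the resulting terms, we get
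\begin{align*}
f=x^*Zy,
\end{align*}
where $x,y$ are scalar unit vectors and $Z$ is a chain of length $d$ with $Z^*Z=ZZ^*=1$.

Let $w=Zy$, so that $w^*w=1$ and $x^*w=f$. Define
\begin{align*}
\Theta=Z(2yy^*-1)Z^*(1-2xx^*)=(2ww^*-1)(1-2xx^*).
\end{align*}
The first expression shows that $\Theta$ is a chain of length $2d$. Hence $x^*\Theta^jw\in K_{(2j+1)d}$. With $v=xf$ and $a=f^*f$, the second expression gives
\begin{align*}
\Theta w=w(1-4a)+2v,\qquad\Theta v=v-2wa.
\end{align*}
Since $x^*w=x^*v=f$, it follows by induction that $x^*\Theta^jw=f\,q_j(a)$ for a polynomial $q_j$ depending only on $j$. The same computation applies to unit vectors $x,w\in\R^2$ with $x^*w=\sin\theta$. In that case $\Theta$ is a rotation of angle $2\theta$, and $x^*\Theta^jw=\sin((2j+1)\theta)$. Thus $q_j=p_j$, which proves \eqref{cheb}.

Now let $u\in\kappa_jY_d$ be unitary, and let $\theta=\pi/(4j+2)$. Choose $f_k\in K_d$ such that $\lambda(f_k)\to(\sin\theta)u$ in $\|\cdot\|_2$. Then
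\begin{align*}
\lambda\big(f_k\,p_j(f_k^*f_k)\big)\to\sin((2j+1)\theta)\,u=u,
\end{align*}
and we conclude by \eqref{cheb}.
\end{proof}

\begin{prop}\label{Prop_unit}
Let $G$ be a unitarisable group. For all large $D$, the norms of $M_D(G)$ and $B(G)$ agree on $A(G)$. In particular, $G$ satisfies \eqref{hyp} for all large $d$.
\end{prop}
\begin{proof}
By Theorem \ref{Thm_Pis} and the open mapping theorem, there are $d$ and $j$ such that $\|\cdot\|_{B(G)}\leq\kappa_j\|\cdot\|_{M_d(G)}$. By \eqref{dualityY} and Hahn--Banach, $\kappa_jY_d$ contains the unit ball of $\VN(G)$. So $Y_{(2j+1)d}$ contains all the unitaries by Lemma \ref{Lem_amp}, and it is the whole unit ball by the Russo--Dye theorem. The result follows from \eqref{dualityY} and \eqref{norms}.
\end{proof}

\section{{\bf Thin sets in non-amenable groups}}\label{Sec_thin}

Let $Q$ be a group and write $[n]=\{1,\ldots,n\}$. We call a set $\Sigma\subset Q\times[n]$ $\varepsilon$\textit{-thin} if each fibre $\Sigma_q=\{i:(q,i)\in\Sigma\}$ has at most $\varepsilon n$ elements. Left translation in the first coordinate preserves this property. The following splitting is of the kind used in \cite{OAI1}; compare \cite[Proposition 2.2]{Ale}.

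\begin{lem}\label{Lem_thin}
Let $Q$ be non-amenable and let $\varepsilon>0$. For arbitrarily large $n$, there are $t_1,\ldots,t_n\in Q$, not necessarily distinct, and $E\subset Q\times[n]$ such that both $E$ and
\begin{align*}
E'=\{(qt_i,i)\ :\ (q,i)\notin E\}
\end{align*}
are $\varepsilon$-thin.
\end{lem}
\begin{proof}
By Kesten's theorem \cite{Kes}, there is a finite symmetric set $S\subset Q$ whose averaging operator has norm less than $1$ on $\ell_2(Q)$. List all the products of $l$ elements of $S$, with repetitions, as $t_1,\ldots,t_n$, where $n=|S|^l$. For all large $l$, the operator
\begin{align*}
Lh(q)=\frac1n\sum_{i=1}^nh(qt_i)=\frac1n\sum_{i=1}^nh(qt_i^{-1})
\end{align*}
has norm less than $\varepsilon$. The function $h=\sum_{k\geq 0}\varepsilon^{-k}L^k\delta_e$ is strictly positive on the subgroup generated by the $t_i$, and it satisfies $Lh\leq\varepsilon h$. Translating it to each left coset of this subgroup, we obtain $h:Q\to(0,\infty)$ with $Lh\leq\varepsilon h$. Define
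\begin{align*}
E=\{(q,i)\ :\ h(qt_i)\geq h(q)\}.
\end{align*}
Then $|E_q|\,h(q)\leq nLh(q)\leq\varepsilon n\,h(q)$. If $(q,i)\in E'$, then $h(qt_i^{-1})>h(q)$, so the same estimate holds for $E'_q$.
\end{proof}

We also need a standard property of random orthogonal matrices.

\begin{lem}\label{Lem_orth}
For every $\eta\in(0,1)$, there is $\varepsilon\in(0,\eta^2]$ with the following property. For all large $n$, there is an $n\times n$ orthogonal matrix $(o_{ij})$ whose submatrices with at most $\varepsilon n$ rows and at most $\varepsilon n$ columns all have norm at most $\eta$.
\end{lem}
\begin{proof}
Choose $\varepsilon\leq\eta^2$ with $2\varepsilon\log(9e/\varepsilon)<\eta^2/8$, and let $r=\lfloor\varepsilon n\rfloor$. For each $I\subset[n]$ of size $r$, take a $\frac14$-net of the unit sphere of $\R^I$ with at most $9^r$ points. The union $\mathcal N$ of these nets has at most $(9e/\varepsilon)^{\varepsilon n}$ points.

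Let $O$ be a Haar distributed orthogonal matrix. For unit vectors $x,y$, the probability that $|\langle Ox,y\rangle|>\eta/2$ is at most $2e^{-n\eta^2/8}$; see \cite[Lemma 2.2]{Bal}. By a union bound, for large $n$ there is $O$ such that $|\langle Ox,y\rangle|\leq\eta/2$ for all $x,y\in\mathcal N$. The norm of a real matrix is at most twice the maximum modulus of its bilinear form on a pair of $\frac14$-nets, so $O$ has the required property.
\end{proof}

We now describe the construction that will be used in the next two sections. Let $\Gamma$ be a group with a normal subgroup $A$ such that $Q=\Gamma/A$ is not amenable, and fix $\eta\in(0,1)$. Choose $\varepsilon$, $n$, $(o_{ij})$, $t_1,\ldots,t_n$, $E$ and $E'$ as in Lemmas \ref{Lem_thin} and \ref{Lem_orth}. These objects depend only on $Q$ and $\eta$. We lift each $t_i$ to an element of $\Gamma$, denoted in the same way.

Suppose that we are given the following elements of $\VN(A)$:
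\begin{itemize}
\item[(a)] a non-zero projection $z$ that is central in $\VN(\Gamma)$;
\item[(b)] matrix units $(e_{ij})_{i,j\in[n]}$ with $\sum_ie_{ii}=z$;
\item[(c)] partial isometries $w_i$ with $w_i^*w_i=e_{ii}$ and $w_iw_i^*=\lambda(t_i)^*e_{ii}\lambda(t_i)$.
\end{itemize}
The partial isometry $\lambda(t_i)w_i$ has $e_{ii}$ as both its initial and final projection. Therefore
\begin{align}\label{def_vu}
v=\sum_{i}e_{ii}\lambda(t_i)w_i,\qquad u=\sum_{i,j}o_{ij}e_{ij}
\end{align}
are unitaries of $z\VN(\Gamma)$.

The algebra $\VN(\Gamma)$ acts on $\HH=\ell_2(\Gamma)z$ by left and right multiplication. We denote left multiplication by $x$ simply by $x$, and right multiplication by $R_x$. For $q\in Q$, let $\HH_q$ consist of the vectors of $\HH$ supported on the coset $q$. This space is invariant under $\VN(A)$ on both sides, and we have an orthogonal decomposition
\begin{align*}
\HH=\bigoplus_{(q,i)\in Q\times[n]}\HH_qe_{ii}.
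\end{align*}
For $\Sigma\subset Q\times[n]$, let $P_\Sigma$ be the projection onto the summands indexed by $\Sigma$. We put
\begin{align*}
P=P_E,\qquad P'=P_{E'},\qquad U=R_uR_v,\qquad\omega=z/\|z\|_2.
\end{align*}
Thus $U\zeta=\zeta vu$, and $U$ is a unitary commuting with left multiplications.

\begin{lem}\label{Lem_key}
We have $R_v(1-P)=P'R_v$. Moreover, for every $s\in\Gamma$,
\begin{align}
\|P\lambda(s)\omega\|\leq\eta,\qquad\|P'\lambda(s)\omega\|&\leq\eta,\label{ends}\\
\|P\lambda(s)U\zeta\|&\leq\|P\zeta\|+\eta\|\zeta\|,\quad\forall\zeta\in\HH.\label{step}
\end{align}
\end{lem}
\begin{proof}
The unitary $R_v$ maps $\HH_qe_{ii}$ into $\HH_{qt_i}e_{ii}$, and $(q,i)\mapsto(qt_i,i)$ is a bijection. This gives the first identity.

The vector $\lambda(s)z$ lies in $\HH_q$ with $q=sA$. If $\Sigma$ is $\varepsilon$-thin, then
\begin{align*}
\|P_\Sigma\lambda(s)z\|^2=\sum_{i\in\Sigma_q}\tau(e_{ii})\leq\varepsilon\tau(z)\leq\eta^2\|z\|_2^2,
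\end{align*}
which proves \eqref{ends}.

Finally, since $\lambda(s)P_\Sigma=P_{s\Sigma}\lambda(s)$, we have
\begin{align*}
P\lambda(s)U(1-P)=\big(P_ER_uP_{sE'}\big)\lambda(s)R_v.
\end{align*}
The operator in brackets preserves each $\HH_q$, where it acts as right multiplication by
\begin{align*}
\sum_{i\in(sE')_q}\ \sum_{j\in E_q}o_{ij}e_{ij}.
\end{align*}
This element has norm at most $\eta$ by Lemma \ref{Lem_orth}. Writing $\zeta=P\zeta+(1-P)\zeta$, we obtain \eqref{step}.
\end{proof}

\section{{\bf Comparison of the norms}}\label{Sec_norms}

We will use the following result, which is \cite[Theorem 1.2]{OAI2}. Here $T^{(n)}$ denotes the diagonal operator $T\oplus\cdots\oplus T$ on $H^n$.

\begin{thm}[OpenAI]\label{Thm_Kad}
There is an absolute constant $c$ with the following property. If $\mathcal M\subset\mathcal B(H)$ is a unital von Neumann algebra, $T\in\mathcal B(H)$, and $X$ is an $n\times n$ matrix over $\mathcal M$, then
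\begin{align*}
\big\|[T^{(n)},X]\big\|\leq c\,\|X\|\sup\big\{\|[T,x]\|\ :\ x\in\mathcal M,\ \|x\|\leq 1\big\}.
\end{align*}
\end{thm}

The next proposition is the analogue for $A(G)$ of the fact, recalled in the introduction, that $M_d(G)\neq B(G)$.

\begin{prop}\label{Prop_ball}
Let $G$ be a non-amenable group, let $d\geq 1$ and $1\leq C<\infty$. Then $C\,Y_d$ does not contain the unit ball of $\VN(G)$.
\end{prop}
\begin{proof}
Assume that it does. Fix an integer $m>6cdC$, and let $\eta=1/(3m)$. We apply the construction of Section \ref{Sec_thin} with $Q=G$. Once $n$ has been chosen, let $A$ be a finite group with an irreducible representation of dimension $n$, such as the symmetric group on $n+1$ points. Let $z$ be the corresponding central projection, and let $(e_{ij})$ be matrix units for $z\VN(A)$. Take $\Gamma=G\times A$, $t_i\in G$ and $w_i=e_{ii}$. Define
\begin{align*}
P_k=U^{-k}PU^k,\qquad T=\sum_{k=0}^{m-1}P_k,\qquad W=(vu)^{m-1}v.
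\end{align*}
We will estimate $\|[T,W^*]\|$ from both sides.

Applying \eqref{step} to $U^k\zeta$, we get
\begin{align}\label{stepk}
\|P_{k+1}\lambda(s)\zeta\|\leq\|P_k\zeta\|+\eta\|\zeta\|,\quad\forall s\in G,\ \forall\zeta\in\HH.
\end{align}
Squaring gives $\lambda(s)^*P_{k+1}\lambda(s)\leq P_k+3\eta$. Since $\lambda(s)^*P_0\lambda(s)\leq 1$, it follows that
\begin{align*}
\lambda(s)^*T\lambda(s)\leq T+1+3m\eta=T+2.
\end{align*}
The same inequality for $s^{-1}$ yields $T\leq\lambda(s)^*T\lambda(s)+2$. Hence $\|[T,\lambda(s)]\|\leq 2$ for all $s\in G$.

Scalar matrices intertwine the amplifications of $T$, so the Leibniz rule applied to \eqref{chain} shows that $\|[T,\lambda(f)]\|\leq 2d$ for all $f\in K_d(G)$. As $\VN(G)$ acts normally on $\HH$, this bound extends to $Y_d$. By our assumption,
\begin{align*}
\|[T,x]\|\leq 2dC\|x\|,\quad\forall x\in\VN(G).
\end{align*}
Both $T$ and $\VN(G)$ commute with the left multiplications by the $e_{ij}$. Using these, we identify $\HH$ with $H^n$, where $H=e_{11}\HH$. Then $T$ becomes $(T|_H)^{(n)}$, and $W^*$ becomes a unitary $n\times n$ matrix over $\VN(G)$. By Theorem \ref{Thm_Kad},
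\begin{align}\label{upper}
\|[T,W^*]\|\leq 2cdC.
\end{align}

For the lower bound, consider the unit vectors $\omega$ and $\omega'=W^*\omega$. By \eqref{ends}, and \eqref{stepk} with $s=e$,
\begin{align*}
\|P_k\omega\|\leq(k+1)\eta\leq\tfrac13,\quad 0\leq k<m.
\end{align*}
On the other hand, $R_vU^{m-1}\omega'=\omega'W=\omega$. Lemma \ref{Lem_key} then gives
\begin{align*}
\|(1-P_{m-1})\omega'\|=\|R_v(1-P)U^{m-1}\omega'\|=\|P'\omega\|\leq\eta.
\end{align*}
So $\|P_{m-1}\omega'\|\geq 1-\eta$, and \eqref{stepk} shows that
\begin{align*}
\|P_k\omega'\|\geq 1-(m-k)\eta\geq\tfrac23,\quad 0\leq k<m.
\end{align*}
Therefore
\begin{align*}
\big\langle[T,W^*]\omega,\omega'\big\rangle=\langle T\omega',\omega'\rangle-\langle T\omega,\omega\rangle\geq m\left(\tfrac49-\tfrac19\right)=\tfrac m3>2cdC.
\end{align*}
This contradicts \eqref{upper}.
\end{proof}

The last ingredient is that the cyclic subgroups of $G$ provide topological generators for the unitary group of $\VN(G)$.

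\begin{lem}\label{Lem_gen}
Let $\mathcal S$ be a $\|\cdot\|_2$-closed subset of the unitary group of $\VN(G)$ with $1\in\mathcal S$. Assume that $\mathcal Sy\subset\mathcal S$ for every $t\in G$ and every unitary $y\in\VN(\langle t\rangle)$. Then $\mathcal S$ is the whole unitary group.
\end{lem}
\begin{proof}
A self-adjoint element $h\in\lambda(\C[G])$ is a finite sum of self-adjoint elements $h_1,\ldots,h_p$ of the form $a\lambda(t)+\bar a\lambda(t^{-1})$, with $a\in\C$ and $t\in G$. By the Lie product formula,
\begin{align*}
e^{\ii h}=\lim_{N\to\infty}\left(e^{\ii h_1/N}\cdots e^{\ii h_p/N}\right)^N
\end{align*}
in norm. Hence $e^{\ii h}\in\mathcal S$.

An arbitrary unitary has the form $e^{\ii h}$ with $h=h^*\in\VN(G)$. Truncating the Fourier series of $h$ to finite symmetric sets, we approximate it in $\|\cdot\|_2$ by self-adjoint elements $h'\in\lambda(\C[G])$. The identity
\begin{align*}
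e^{\ii h}-e^{\ii h'}=\ii\int_0^1e^{\ii\theta h}(h-h')e^{\ii(1-\theta)h'}\,d\theta
\end{align*}
shows that $\|e^{\ii h}-e^{\ii h'}\|_2\leq\|h-h'\|_2$. Thus $e^{\ii h}\in\mathcal S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm_2}]
Let $D=(2j+1)d$, and suppose that $C_G(d,D+1)\leq\kappa_j$. By \eqref{polar}, this means that $Y_{D+1}\subset\kappa_jY_d$. Let $\mathcal S$ be the set of unitaries in $\kappa_jY_d$. It is $\|\cdot\|_2$-closed and it contains $1$.

Take $x\in\mathcal S$, $t\in G$, and a unitary $y\in\VN(\langle t\rangle)$. By Lemma \ref{Lem_amp}, $x\in Y_D$. Since cyclic groups are amenable, Lemma \ref{Lem_amen} gives $y\in Y_2$. By \eqref{prod},
\begin{align*}
xy\in Y_DY_2\subset Y_{D+1}\subset\kappa_jY_d,
\end{align*}
so $xy\in\mathcal S$. Lemma \ref{Lem_gen} now shows that $\kappa_jY_d$ contains every unitary. Being closed and convex, it contains the unit ball of $\VN(G)$ by the Russo--Dye theorem. This contradicts Proposition \ref{Prop_ball}.

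The remaining assertions follow because $\kappa_0=1$, $\kappa_1=2$, $\kappa_j\geq(4j+2)/\pi$, and $C_G(d,D)$ is non-decreasing in $D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm_1}]
If \eqref{hyp} holds, then $C_G(d,d+1)=1$, and $G$ is amenable by Theorem \ref{Thm_2} with $j=0$. Conversely, if $G$ is amenable, then $Y_2$ is the unit ball of $\VN(G)$ by Lemma \ref{Lem_amen}. By \eqref{dualityY} and \eqref{norms}, all the $M_d$-norms with $d\geq 2$ then agree on $\C[G]$.
\end{proof}

\section{{\bf Strict inclusions}}\label{Sec_strict}

We now turn to the spaces $M_d(G)$ themselves. By the open mapping theorem, $M_d(G)=M_{d+1}(G)$ can hold only if the two norms are equivalent. Tensor powers turn the gap given by Theorem \ref{Thm_1} into an unbounded one, and this yields another characterisation of amenability.

\begin{cor}\label{Cor_power}
Let $G$ be a group, let $\Gamma=\bigoplus_\N G$, and let $d\geq 2$. Then $G$ is amenable if and only if $M_d(\Gamma)=M_{d+1}(\Gamma)$.
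\end{cor}
\begin{proof}
If $G$ is amenable, then so is $\Gamma$, and both spaces equal $B(\Gamma)$ by \cite{Boz}.

If $G$ is not amenable, Theorem \ref{Thm_1} and \eqref{duality} provide $\varphi\in\C[G]$ and $f\in K_{d+1}(G)$ with $\|\varphi\|_{M_d(G)}=1<|\langle\varphi,f\rangle|$. Define $\varphi_k:\Gamma\to\C$ by
\begin{align*}
\varphi_k(s_1,s_2,\ldots)=\varphi(s_1)\cdots\varphi(s_k).
\end{align*}
Taking tensor products of factorisations, we see that $\|\varphi_k\|_{M_d(\Gamma)}\leq 1$. Taking tensor products of the factors in \eqref{chain}, we see that $f^{\otimes k}\in K_{d+1}(G^k)\subset K_{d+1}(\Gamma)$. Therefore
\begin{align*}
\|\varphi_k\|_{M_{d+1}(\Gamma)}\geq|\langle\varphi,f\rangle|^k\to\infty,
\end{align*}
and the two norms are not equivalent.
\end{proof}

Under the hypothesis of Theorem \ref{Thm_3}, the matrix units of Section \ref{Sec_thin} can be found inside $\VN(G)$. This makes Theorem \ref{Thm_Kad} unnecessary, and it allows us to count letters exactly.

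\begin{proof}[Proof of Theorem \ref{Thm_3}]
Let $A\lhd G$ be amenable and not virtually abelian. Then $Q=G/A$ is not amenable. Fix $\eta\in(0,1)$. We apply the construction of Section \ref{Sec_thin} with $\Gamma=G$, so we must first find elements as in (a), (b) and (c).

The von Neumann algebra of a discrete group is of type I only if the group is virtually abelian \cite{Kan,Smi}. Hence the type $\mathrm{II}_1$ summand $z\VN(A)$ of $\VN(A)$ is non-zero. The projection $z$ is fixed by every automorphism of $\VN(A)$, so it commutes with $\lambda(G)$. In an algebra of type $\mathrm{II}_1$, the unit is a sum of $n$ equivalent projections, which gives the matrix units $(e_{ij})$. For $t\in G$, the family $(\lambda(t)^*e_{ij}\lambda(t))$ is another system of matrix units in $z\VN(A)$ with unit $z$. Thus $e_{ii}$ and $\lambda(t_i)^*e_{ii}\lambda(t_i)$ both have centre-valued trace $z/n$ in $\VN(A)$. They are therefore equivalent in $\VN(A)$, which gives the $w_i$.

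Let $m=d-1\geq 1$, and define $W=(vu)^{m-1}v$ as before. Let $\varphi\in A(G)$ be given by
\begin{align*}
\langle\varphi,x\rangle=\langle x\,\omega W,\omega\rangle=\langle xR_vU^{m-1}\omega,\omega\rangle,\quad\forall x\in\VN(G).
\end{align*}

We first bound the $M_{d+1}$-norm of $\varphi$ from below. By \eqref{def_vu}, $v=a\lambda(D)b$, where $a$ is the row $(e_{11},\ldots,e_{nn})$, $D=\operatorname{diag}(\delta_{t_i})$, and $b$ is the column with entries $w_i$. Since $aa^*=b^*b=z$, the matrices $a$, $b$ and $bua$ are contractions over $\VN(A)$. The product
\begin{align*}
W=a\lambda(D)(bua)\lambda(D)\cdots(bua)\lambda(D)b
\end{align*}
contains $m$ letters. By Lemma \ref{Lem_amen}, $W$ belongs to $Y_{m+2}=Y_{d+1}$, and hence so does $W^*$. By \eqref{dualityY},
\begin{align}\label{low}
\|\varphi\|_{M_{d+1}(G)}\geq\langle\varphi,W^*\rangle=1.
\end{align}

Next we bound the $M_d$-norm of $\varphi$ from above. Let $f\in K_d$ be as in \eqref{chain}. We let $P$, $P'$, $U$ and $R_v$ act coordinatewise on columns of vectors of $\HH$, so that they commute with the scalar matrices $\alpha_k$. By the triangle inequality in $\ell_2$, the estimate \eqref{step} remains true for columns, with $\lambda(D_k)$ in place of $\lambda(s)$. Define columns
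\begin{align*}
\zeta_1&=\alpha_{d-1}\lambda(D_d)\alpha_d\,\omega,\\
\zeta_{k+1}&=\alpha_{d-k-1}\lambda(D_{d-k})U\zeta_k\qquad(1\leq k<m),\\
\xi&=\lambda(D_1)^*\alpha_0^*\,\omega.
\end{align*}
They all have norm at most $1$. By \eqref{ends}, $\|P\zeta_1\|\leq\eta$ and $\|P'\xi\|\leq\eta$. By \eqref{step} and induction, $\|P\zeta_m\|\leq m\eta$. Since $R_v(1-P)=P'R_v$, we have
\begin{align*}
\langle\varphi,f\rangle=\langle R_v\zeta_m,\xi\rangle=\langle R_vP\zeta_m,\xi\rangle+\langle R_v\zeta_m,P'\xi\rangle.
\end{align*}
Hence $|\langle\varphi,f\rangle|\leq(m+1)\eta=d\eta$, and \eqref{duality} gives $\|\varphi\|_{M_d(G)}\leq d\eta$.

Combining this with \eqref{low} and the density of $\C[G]$ in $A(G)$, we get $C_G(d,d+1)\geq 1/(d\eta)$. Since $\eta$ was arbitrary, the theorem follows.
\end{proof}

The strictness of the inclusions passes from subquotients to the ambient group.

\begin{cor}\label{Cor_sub}
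Suppose that some quotient of a subgroup of $G$ either satisfies the hypothesis of Theorem \ref{Thm_3}, or is isomorphic to $\bigoplus_\N G_0$ with $G_0$ non-amenable. Then $M_{d+1}(G)\neq M_d(G)$ for all $d\geq 2$.
\end{cor}
\begin{proof}
By Theorem \ref{Thm_3} or Corollary \ref{Cor_power}, the subquotient carries a function in $M_d$ that is not in $M_{d+1}$. Compose it with the quotient map and extend it by zero to $G$. The resulting function is in $M_d(G)$ by \cite[Lemma 2.1]{Ver2}. It is not in $M_{d+1}(G)$, because a factorisation of length $d+1$ could be restricted to the subgroup and composed with a set-theoretic section of the quotient map.
\end{proof}

For example, if $G_0$ is any non-amenable group, Corollary \ref{Cor_sub} applies to $G_0\wr\Z$, and to $\Lambda\wr G_0$ for every non-abelian amenable group $\Lambda$.

\begin{thebibliography}{99}

\bibitem{Ale} V.~Alekseev. A geometric account of the solution to the Dixmier unitarisability problem. Preprint, arXiv:2612.48798.

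\bibitem{ABP} S.~Arunachalam, J.~Bri\"et, and C.~Palazuelos. Quantum query algorithms are completely bounded forms. \emph{SIAM J. Comput.}, 48:903--925, 2019.

\bibitem{Bal} K.~Ball. An elementary introduction to modern convex geometry. In \emph{Flavors of geometry}, pages 1--58. Cambridge Univ. Press, 1997.

\bibitem{BCCKS} D.~W. Berry, A.~M. Childs, R.~Cleve, R.~Kothari, and R.~D. Somma. Exponential improvement in precision for simulating sparse Hamiltonians. In \emph{Proceedings of STOC 2014}, pages 283--292.

\bibitem{BlePau} D.~P. Blecher and V.~I. Paulsen. Explicit construction of universal operator algebras and applications to polynomial factorization. \emph{Proc. Amer. Math. Soc.}, 112:839--850, 1991.

\bibitem{Boz} M.~Bo\.zejko. Positive definite bounded matrices and a characterization of amenable groups. \emph{Proc. Amer. Math. Soc.}, 95:357--360, 1985.

\bibitem{Day} M.~M. Day. Means for the bounded functions and ergodicity of the bounded representations of semi-groups. \emph{Trans. Amer. Math. Soc.}, 69:276--291, 1950.

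\bibitem{Dix} J.~Dixmier. Les moyennes invariantes dans les semi-groupes et leurs applications. \emph{Acta Sci. Math. (Szeged)}, 12:213--227, 1950.

\bibitem{Kan} E.~Kaniuth. Der Typ der regul\"aren Darstellung diskreter Gruppen. \emph{Math. Ann.}, 182:334--339, 1969.

\bibitem{Kes} H.~Kesten. Full Banach mean values on countable groups. \emph{Math. Scand.}, 7:146--156, 1959.

\bibitem{OAI1} OpenAI. Unitarizability implies amenability for discrete groups. Preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{OAI2} OpenAI. Kadison's similarity theorem through uniform derivation estimates. Preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{Pau} V.~Paulsen. \emph{Completely bounded maps and operator algebras}. Cambridge Univ. Press, 2002.

\bibitem{Pis2} G.~Pisier. Remarks on the similarity degree of an operator algebra. \emph{Internat. J. Math.}, 12:403--414, 2001.

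\bibitem{Pis} G.~Pisier. Are unitarizable groups amenable? In \emph{Infinite groups: geometric, combinatorial and dynamical aspects}, volume 248 of \emph{Progr. Math.}, pages 323--362. Birkh\"auser, 2005.

\bibitem{Smi} M.~Smith. Regular representations of discrete groups. \emph{J. Funct. Anal.}, 11:401--406, 1972.

\bibitem{Ver} I.~Vergara. The $M_d$-approximation property and unitarisability. \emph{Proc. Amer. Math. Soc.}, 151:1209--1220, 2023.

\bibitem{Ver2} I.~Vergara. Some remarks on $M_d$-multipliers and approximation properties. Preprint, arXiv:2509.07861.

\end{thebibliography}

\end{document}
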